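# The Value of Recall in the $k$-Server Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

A memoryless algorithm for the $k$-server problem chooses its move from the current server positions and the current request alone. Whether such an algorithm can have a polynomial competitive ratio on every metric space is a question going back to Raghavan and Snir (1989). The best bound we know of is $O(2^k\log k)$, for their Harmonic algorithm. We answer the question affirmatively: a reweighted version of Harmonic is $k^{O(1)}$-competitive on every metric space, against adaptive online adversaries. We also show that Harmonic itself is $k^{O(\log k)}$-competitive. Both proofs use a matching potential that discounts distances according to the number of nearby adversary servers. It follows that the worst-case *value of recall* in the $k$-server problem is $k^{\Theta(1)}$.

## 1 Introduction

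In the $k$-server problem, $k$ servers occupy points of a metric space. Requests arrive one at a time, and a server must travel to each request before the next is revealed. The problem was introduced by Manasse et al. (1990), and it contains paging and weighted caching as special cases. The work function algorithm travels at most $2k-1$ times as far as the offline optimum (Koutsoupias and Papadimitriou, 1995). To do so, it maintains a large summary of the entire request history.

Raghavan and Snir (1989) asked how much of this memory can be replaced by coin flips. Their algorithm, Harmonic, stores nothing. It moves each server with probability inversely proportional to that server's distance from the request. Its competitive ratio is at least $k(k+1)/2$ in the worst case, and this is conjectured to be tight. Grove (1991) proved the first upper bound valid for all $k$, and Bartal and Grove (2000) improved it to $O(2^k\log k)$. To our knowledge, no subexponential bound has been obtained since for any memoryless algorithm on general metrics.

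Berker et al. (2024) offer a useful way to view this gap. They define the *value of recall* of a game as the factor by which a player's performance improves when its memory is restored. They bound it through *absentmindedness*, meaning repeated visits to one information set, and through a *branching factor*, which counts the outcomes that a forgetful player may have to guess among. A memoryless server algorithm is an absentminded player whose information sets are pairs of a configuration and a request. We therefore ask: *is the value of recall in the $k$-server problem polynomial or exponential in $k$?*

### 1.1 A complication: most moves look like mistakes

Place the $k$ servers on distinct leaves of a star with unit edges, and request the center. Suppose the adversary covers the center and all but one of those leaves. Only one server is the right one to move, and a memoryless algorithm cannot tell which. Every other move doubles the matching distance between the two configurations.

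This is a $k$-way branching, loosely resembling those of Berker et al. A single branching costs only a polynomial factor. A general metric, however, can present a new branching at each of many scales, and the factors then threaten to multiply.

Our approach is to measure branching locally. The branching around a server, at a given radius, is the number of adversary servers within that radius. We discount the distance that the server still has to travel each time this number grows by a constant factor. This happens only $O(\log k)$ times, however many scales the metric has.

### 1.2 Overview of our results

We first build a potential function from the local branching factors, and reduce competitiveness to one inequality at each information set (Section 3). A short argument then gives a quasi-polynomial bound for Harmonic.

**Theorem 1.** *On every metric space, Harmonic is $k^{O(\log k)}$-competitive against adaptive online adversaries.*

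This proof loses a factor polynomial in $k$ at each discount, because a distant crowd of servers attracts a large share of Harmonic's probability. We therefore introduce *Thinned Harmonic*, which limits the weight of such crowds. It loses only a constant factor at each discount, which gives our main result.

**Theorem 2.** *On every metric space, the memoryless algorithm Thinned Harmonic is $k^{O(1)}$-competitive against adaptive online adversaries.*

The algorithm looks only at the $k$ distances from the request to the servers. Together with a known lower bound, Theorem 2 shows that the worst-case value of recall is polynomial (Corollary 1).

Our exponent is very large: the proof gives $O(k^{14000})$, and we have not tried to optimize it. The conjectured ratio $k(k+1)/2$ for Harmonic is not settled here.

## 2 Preliminaries

### 2.1 The $k$-server game

Fix a metric space $(\mathcal M,d)$. A *configuration* is a multiset of $k$ points. We write $X$ for the algorithm's configuration and $A$ for the adversary's. Points of $A$ are always counted with multiplicity. The closed ball of radius $u$ around $x$ is $B(x,u)$, and $z_+=\max\{z,0\}$.

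The game lasts an arbitrary finite number of rounds. In each round, the adversary names a request $r$ and moves its own servers so that $r\in A$. The algorithm then serves $r$. Each side pays the distance that its servers travel.

An *adaptive online* adversary sees all earlier moves of the algorithm. An *oblivious* adversary fixes its requests and moves in advance, and is therefore a special case (Ben-David et al., 1994). An algorithm is *$c$-competitive* if its expected cost is at most $c$ times the adversary's expected cost, plus a constant that depends only on the initial configurations.

### 2.2 Memoryless algorithms

**Definition 1.** A *memoryless* algorithm does nothing when $r\in X$. Otherwise, it moves one server to $r$, drawn from a distribution that depends only on the multiset $X$ and on $r$.

Both of our algorithms have the following form. Let $d_i=d(x_i,r)>0$ be the distance from server $i$ to the request. A *weighted harmonic rule* computes weights $\lambda_i\in(0,1]$ from these distances, and moves server $i$ with probability
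$$\frac{\lambda_i}{Z\,d_i},\qquad\text{where } Z=\sum_{l=1}^k\frac{\lambda_l}{d_l}.$$
Harmonic is the rule with $\lambda_i\equiv1$.

**Definition 2** (Value of recall). For a metric space with more than $k$ points, divide the best competitive ratio of a memoryless algorithm by the best ratio of an arbitrary randomized algorithm, both against oblivious adversaries. Let $\mathrm{VoR}(k)$ be the supremum of this quotient over all such spaces.

Recall is already valuable in paging.

**Proposition 1** (Raghavan and Snir, 1989; Coppersmith et al., 1993; Fiat et al., 1991). *On the uniform metric with $k+1$ points, every memoryless algorithm has ratio at least $k$ against oblivious adversaries, whereas the randomized marking algorithm has ratio $O(\log k)$.*

## 3 Pricing Local Branching

Throughout this section, fix parameters $b\in(1,2]$, $C\ge20$ and $\Gamma\ge16C$. Let $J=\lfloor\log_b k\rfloor+1$. We call $j\in\{0,\dots,J\}$ a *level*, and give it the price $c_j=\Gamma^{-j}$.

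**Definition 3** (Branching radii and potential). Let $R_j(x)$ be the least $u\geq0$ for which $B(x,u)$ contains at least $b^j$ points of $A$. In particular, $R_j(x)$ is finite for $j<J$, and $R_J(x)=\infty$. Put $\rho_j(x)=R_j(x)/C$, and define
$$\psi(x,y)=\sum_{j=0}^J c_j\min\{d(x,y),\rho_j(x)\}.$$
The potential $\Phi(X,A)$ is the minimum of $\sum_i\psi(x_i,a_i)$ over all perfect matchings $(x_i,a_i)_{i=1}^k$ between $X$ and $A$.

Thus the first stretch of a server's journey is expensive, and each growth of the branching factor by $b$ makes the remainder cheaper by about $\Gamma$. Each finite $R_j$ is an order statistic of the distances to $A$. It is therefore $1$-Lipschitz in $x$ and in each point of $A$.

### 3.1 One inequality per information set

Consider a request $r\in A\setminus X$. Fix an optimal matching, labeled so that $a_1=r$. Let $o=x_1$ be the server matched to the request, and write
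$$D=d_1=d(o,r),\qquad D_i=d(o,x_i),\qquad L_i=d(o,a_i),\qquad \ell_i=d(x_i,a_i).$$
Note that $|D_i-D|\le d_i$ and $|D_i-d_i|\le D$. We abbreviate $R_j=R_j(o)$ and $\rho_j=\rho_j(o)$.

If server $i$ moves to $r$, we can match it to $r$ and, when $i\neq1$, match $o$ to $a_i$. The potential therefore changes by at most
$$\Delta_i=\psi(o,a_i)-\psi(o,r)-\psi(x_i,a_i)=\sum_jc_j\Delta_i^j,$$
where
$$\Delta_i^j=\min\{L_i,\rho_j\}-\min\{D,\rho_j\}-\min\{\ell_i,\rho_j(x_i)\}.$$

The algorithm knows neither $A$ nor $o$, so one randomized action must work for all of them.

**Lemma 1.** *Suppose that $\kappa>0$ and that a weighted harmonic rule always satisfies*
$$\sum_i\lambda_i\frac{\Delta_i}{d_i}\le-\kappa\,c_J.\tag{1}$$
*Then it is $(2k^2\Gamma^J/\kappa)$-competitive against adaptive online adversaries.*

The proofs of all lemmas are in Appendix A.

### 3.2 Which moves help and which hurt

Let $h$ be the least level with $\rho_h>D$. Since $r\in A$, we have $R_0\le D$, so $1\le h\le J$.

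Call server $i$ *$j$-close* if $L_i<R_j$, and *$j$-remote* otherwise. These terms describe the position of the server's partner $a_i$. Let $N_j$ be the set of $j$-close servers. By the definition of $R_j$,
$$|N_j|<b^j.$$

**Lemma 2.** *The following hold for every server $i$.*

(a) *$\Delta_i^j\le d_i$ at every level $j$.*

(b) *$\Delta_i^j\le0$ if $j<h$.*

(c) *If $j\ge h$ and $i$ is $j$-remote, then $\Delta_i^j\le\min\{\rho_j,D_i/C\}-D\le\min\{\rho_j,d_i/C\}$.*

(d) *Suppose that $j\ge h$, that $i$ is $j$-remote, and that $d_i\le R_j/4$. Then $B_i=B(x_i,d_i/10)$ lies in the open ball of radius $R_j$ around $o$. If $B_i$ contains fewer than $b^{j-1}$ points of $A$, then*
$$\Delta_i^{j-1}\le(\rho_{j-1}-D)_+-\frac{d_i}{10C}.$$

So few servers can hurt much at any one level. We next find servers that help. Put $\tau_j=\min\{D,\rho_j\}$, and call a level $j\in\{1,\dots,h\}$ *flat* if $R_{j-1}\le\tau_j/2$.

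If some level is flat, let $f$ be the largest one and let $I=\{i:L_i\le\tau_f/2\}$. Otherwise, let $f=0$ and $I=\{1\}$. In both cases, put $n=h-f$. Note that $I\subseteq N_h$.

**Lemma 3.** *The set $I$ has the following properties.*

(a) *$|I|\ge b^{h-n-1}$.*

(b) *Every $i\in I$ has $\Delta_i^j\le0$ at all levels, and $\Delta_i\le-\frac13c_h\left(\frac{\Gamma}{2C}\right)^nd_i$.*

(c) *Every $i\in I$ has $d_i\le4\rho_h$ if $n=0$, and $d_i\le4D$ if $n\ge1$.*

Thus either the helpful servers make up most of $N_h$, which is the case $n=0$, or each of them helps by a large amount.

## 4 Bounding the Value of Recall

### 4.1 A quasi-polynomial bound for Harmonic

*Proof of Theorem 1.* Take $b=1.2$, $C=20k$ and $\Gamma=16Ck=320k^2$. We verify (1) with $\kappa=1/20$.

Suppose first that $n\ge1$. By Lemma 3, some server has $\Delta_i/d_i\le-\frac83kc_h$. By Lemma 2(a) and (b), every other server has $\Delta_i/d_i\le\sum_{j\ge h}c_j\le2c_h$. The sum in (1) is therefore at most $-\frac23kc_h$.

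Now suppose that $n=0$. The servers in $I$ contribute at most $-c_hb^{h-1}/3$ in total. For the other servers, levels below $h$ contribute nothing positive. At a level $j\ge h$, a close server contributes at most $c_j$ and a remote server at most $c_j/C$. Since $|N_h\setminus I|\le(b-1)b^{h-1}$, we obtain
$$\begin{aligned}
\sum_i\frac{\Delta_i}{d_i}
&\le-\frac{c_hb^{h-1}}3+c_h\Big((b-1)b^{h-1}+\frac kC\Big)+\sum_{j>h}c_j\Big(b^j+\frac kC\Big)\\
&\le c_hb^{h-1}\Big(-\frac13+0.2+0.05+0.01\Big)\le-\frac{c_h}{20}.
\end{aligned}$$

As $c_h\ge c_J$, Lemma 1 gives the ratio $40k^2(320k^2)^J=k^{O(\log k)}$. ∎

We needed $C\geq k$ to control the remote servers, and this forced $\Gamma$ to grow with $k$. A polynomial bound requires both parameters to be constants.

### 4.2 Thinning the crowds

Fix $K=2^{10}$ and $S=K^2$. Given a request, let $\delta=\min_id_i$ and $m(t)=|\{i:d_i\le t\}|$. For $t\ge\delta$, let $s(t)$ be the least integer $s\ge1$ with $t\le S^s\delta$. We say that server $i$ lies in *shell* $s(d_i)$.

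**Definition 4** (Thinned Harmonic). Put $m_0=M_0=1$. For $s\ge1$, put
$$m_s=m(S^s\delta),\qquad M_s=M_{s-1}\min\Big\{K,\frac{m_s}{m_{s-1}}\Big\}.$$
For a server $i$ in shell $s$, let $t_i$ be the least number of the form $2^u\delta$, with $u\in\{0,1,\dots\}$, such that $t_i\ge d_i$. Thinned Harmonic is the weighted harmonic rule with
$$\lambda_i=\max\Big\{\frac{M_s}{m_s},\ \frac{M_{s-1}}{S\,m(t_i)}\Big\}.$$

The first term limits the growth of the total weight to a factor of about $K$ per shell. The second keeps a server from being swamped by a more distant crowd in its own shell. If no shell multiplies the server count by more than $K$, the rule coincides with Harmonic.

For a set $Y$ of servers, write $\lambda(Y)=\sum_{i\in Y}\lambda_i$. For $t\ge\delta$, write
$$M(t)=M_{s(t)},\qquad P(t)=\{i:d_i\le S^{s(t)}\delta\}.$$
The set $P(t)$ contains every server with $d_i\le t$, and none with $d_i>St$.

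**Lemma 4.** *The weights lie in $(0,1]$, the function $M$ is nondecreasing, and the following hold for all $t\ge\delta$.*

(a) *$M(t)\ge1$, $\;M(St)\le KM(t)$, and $\lambda(P(t))\le2M(t)$.*

(b) *If $Y\subseteq P(t)$, then $\lambda(Y)\ge M(t)\,|Y|/|P(t)|$.*

(c) *Every set $Y$ of servers has $\lambda(Y)\le M(t)\big(|Y|/|P(t)|+3/K\big)$.*

(d) *If $t=2^u\delta$ for an integer $u\geq0$, then every server with $d_i\le t$ has $\lambda_i\ge M(t)/(K^3m(t))$.*

### 4.3 A polynomial bound

For Thinned Harmonic, we use the potential with the constant parameters
$$b=1.01,\qquad C=K^{12}=S^6,\qquad\Gamma=K^{20}.$$

Split the left side of (1) into its terms $c_j\lambda_i\Delta_i^j/d_i$. Let $G$ be the sum of the absolute values of the negative terms. By Lemma 2(b), positive terms occur only at levels $j\ge h$. Let $U_{\rm cl}$ be the sum of the positive terms with $i\in N_j$, and let $U_{\rm rem}$ be the sum of those with $i\notin N_j$. The left side of (1) is then
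$$U_{\rm cl}+U_{\rm rem}-G.$$
Finally, put $V=\sum_{j\ge h}c_j\lambda(N_j)$. By Lemma 2(a), $U_{\rm cl}\le V$.

The next two lemmas bound the two sources of loss separately.

**Lemma 5** (Close servers). *We have $G\ge c_hM(D)/21$, $\;U_{\rm cl}\le0.3\,G$, and $V\le100\,G$.*

**Lemma 6** (Remote servers). *We have $U_{\rm rem}\le16K^{-2}c_hM(D)+8K^{-9}V+160K^{-17}G$.*

*Proof of Theorem 2.* Lemmas 5 and 6 give
$$U_{\rm cl}+U_{\rm rem}\le\big(0.3+336K^{-2}+800K^{-9}+160K^{-17}\big)G\le G/2.$$
Hence the left side of (1) is at most $-G/2\le-c_J/42$. By Lemma 1, the competitive ratio is at most
$$84k^2\Gamma^J\le84\,\Gamma\,k^{2+\ln\Gamma/\ln b}=O(k^{14000}).\qquad∎$$

Every competitive ratio is at least $1$, so Theorem 2 bounds the value of recall from above. Proposition 1 bounds it from below.

**Corollary 1.** *We have $\Omega(k/\log k)\le\mathrm{VoR}(k)\le k^{O(1)}$.*

## 5 Further Related Work

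**Memoryless server algorithms.** The closest earlier results are those of Grove (1991) and Bartal and Grove (2000). Their potentials are also based on matchings, and the rematching step in Section 3.1 is standard in that literature. Harmonic is $3$-competitive for two servers (Chrobak and Larmore, 1992), and $k(k+1)/2$-competitive against the restricted class of *lazy* adversaries (Bartal et al., 2002). Coppersmith et al. (1993) gave a $k$-competitive memoryless algorithm for resistive metrics, a class that includes trees. Koutsoupias (2009) surveys the area.

**Where forgetting is expensive.** Theorem 2 contrasts with two nearby problems. Against adaptive online adversaries, memoryless algorithms need an exponential ratio for the $k$-taxi problem on hierarchically separated trees (Coester and Koutsoupias, 2019). They need a doubly exponential ratio for weighted servers on uniform metrics (Chiplunkar and Vishwanathan, 2013).

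**The value of recall.** From Berker et al. (2024) we take the comparison with a perfect-recall player. Our local branching factor loosely resembles their branching factor. Lemma 1 is the classical potential method, and it plays the role of their smoothness condition: deviations at single information sets are compared with a fixed benchmark. Their quantitative bounds depend on the whole game tree, so they do not apply directly to arbitrarily long request sequences. We use none of their theorems as a black box. The complexity of computing the value of recall is studied further by Berker et al. (2026).

**Density radii.** Radii defined by the contents of a ball appear in facility location (Mettu and Plaxton, 2003). Indexing scales by volume rather than by distance is the idea behind measured descent (Krauthgamer et al., 2005). Our levels are organized in the same spirit.

## 6 Conclusions and Future Research

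We showed that forgetting the entire history costs only a polynomial factor in the $k$-server problem, and that Harmonic is quasi-polynomially competitive. Two questions remain. The first is whether Harmonic itself is polynomially competitive, which would be a step toward the conjectured ratio $k(k+1)/2$. Our branching radii count only the adversary's servers, and also counting crowds of the algorithm's servers is a natural next attempt. The second is the correct exponent in Corollary 1. In particular, we do not know whether some memoryless algorithm is $O(k)$-competitive on every metric space.

## A Omitted Proofs

### A.1 Proof of Lemma 1

Suppose that the adversary moves one server a distance $z$, and keep the matching fixed. Each term $\min\{d(x_i,a_i),\rho_j(x_i)\}$ changes by at most $z$. Since $\sum_jc_j\le2$, the potential increases by at most $2kz$.

Now consider the algorithm's move. If $r\in X$, there is no cost and no change in potential. Otherwise, the expected cost is $\sum_i\lambda_i/Z\le k/Z$. By (1), the expected decrease in $\Phi$ is at least $\kappa c_J/Z$. So, conditional on the history, the expected cost is at most $k\Gamma^J/\kappa$ times the expected decrease in $\Phi$.

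Summing over the rounds and using $\Phi\ge0$ gives
$$\mathbb E[\text{algorithm's cost}]\le\frac{k\Gamma^J}{\kappa}\Big(2k\,\mathbb E[\text{adversary's cost}]+\Phi_{\rm initial}\Big).\qquad∎$$

### A.2 Proof of Lemma 2

**(a)** We first claim that
$$\min\{L_i,\rho_j\}\le\min\{D_i,\rho_j\}+\min\{\ell_i,\rho_j(x_i)\}.$$
If the last minimum equals $\ell_i$, this follows from $L_i\le D_i+\ell_i$. Otherwise, that minimum equals $\rho_j(x_i)\ge(\rho_j-D_i)_+$, and the right side is at least $\rho_j$. This proves the claim. Consequently,
$$\Delta_i^j\le\min\{D_i,\rho_j\}-\min\{D,\rho_j\}\le|D_i-D|\le d_i.$$

**(b)** If $j<h$, then $\min\{D,\rho_j\}=\rho_j\ge\min\{L_i,\rho_j\}$.

**(c)** Since $L_i\ge R_j$, we have $\ell_i\ge R_j-D_i$. We also have $R_j(x_i)\ge R_j-D_i$. Hence
$$\min\{\ell_i,\rho_j(x_i)\}\ge(\rho_j-D_i/C)_+.$$
As $D<\rho_j\le L_i$, it follows that
$$\Delta_i^j\le\rho_j-D-(\rho_j-D_i/C)_+=\min\{\rho_j,D_i/C\}-D.$$
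The second inequality in (c) follows from $D_i\le d_i+D$.

**(d)** We have $D<R_j/C\le R_j/20$, so $D_i\le d_i+D\le0.3R_j$. Every point of $B_i$ is therefore within $0.325R_j$ of $o$. Also, $\ell_i\ge R_j-D_i\ge d_i$.

If $B_i$ contains fewer than $b^{j-1}$ points of $A$, then $\rho_{j-1}(x_i)>d_i/(10C)$. Thus
$$\Delta_i^{j-1}\le\rho_{j-1}-\min\{D,\rho_{j-1}\}-\frac{d_i}{10C},$$
as claimed. ∎

We will use part (d) together with the following observation. The open ball of radius $R_j$ around $o$ contains fewer than $b^j\le2b^{j-1}$ points of $A$. Therefore:

> **(∗)** Two subsets of this open ball that each contain at least $b^{j-1}$ points of $A$ must intersect.

### A.3 Proof of Lemma 3

A level $j$ with $f<j\le h$ is not flat, so $\tau_{j-1}=\rho_{j-1}>\tau_j/(2C)$. Since $\tau_h=D$, this yields
$$c_f\tau_f\ge c_hD\Big(\frac{\Gamma}{2C}\Big)^n.\tag{2}$$

Suppose that $f=0$. Then $I=\{1\}$, $n=h\geq1$ and $d_1=D$. Moreover, $\Delta_1^j=-\tau_j$ for every $j$. All three claims follow, using (2) for part (b). From now on, assume that $f\ge1$.

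**(a)** Flatness gives $R_{f-1}\le\tau_f/2$, so $|I|\ge b^{f-1}$.

**(b)** Fix $i\in I$. Since $L_i\le D$, every $\Delta_i^j$ is nonpositive. Moreover,
$$E:=\psi(o,r)-\psi(o,a_i)\ge c_f\tau_f/2>0.$$
Define $g(t)=\sum_jc_j\min\{t,\rho_j(x_i)\}$. This function is concave and nondecreasing, and $g(0)=0$. Exchanging the partners of $o$ and $x_i$ cannot improve an optimal matching, so
$$g(d_i)-g(\ell_i)\ge E.\tag{3}$$
In particular,
$$0<d_i-\ell_i\le d(a_i,r)\le L_i+D\le3D/2.$$
By concavity and (3), $g(\ell_i)\ge\ell_iE/(d_i-\ell_i)$. Hence
$$-\Delta_i=E+g(\ell_i)\ge\frac{E\,d_i}{d_i-\ell_i}\ge\frac{c_f\tau_f}{3D}\,d_i.$$
Now apply (2).

**(c)** We show that
$$E>3Dc_{l+1}\ \text{ for a level }l<J\quad\Longrightarrow\quad d_i\le2\rho_l+2D.\tag{4}$$
If $\rho_l(x_i)\le\ell_i$, then only levels above $l$ contribute to $g(d_i)-g(\ell_i)$. That difference is then at most $\frac32D\cdot2c_{l+1}<E$, contradicting (3). So
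$$\ell_i<\rho_l(x_i)\le\rho_l+\frac{D_i}C\le\rho_l+\frac{\ell_i+D/2}{C}.$$
It follows that $\ell_i\le2\rho_l+D/2$. Since $d_i\le\ell_i+3D/2$, this proves (4).

If $n=0$ and $h=J$, claim (c) is vacuous. If $n=0$ and $h<J$, then $E\ge c_hD/2>3Dc_{h+1}$. Taking $l=h$ in (4) gives $d_i\le2\rho_h+2D\le4\rho_h$.

If $n\ge1$, then (2) and $\Gamma\ge16C$ give $E\ge4Dc_h$. Taking $l=h-1$ in (4) gives $d_i\le2\rho_{h-1}+2D\le4D$. ∎

### A.4 Proof of Lemma 4

Put $w_s=M_s/m_s$, so that $w_0=1$. Call shell $s$ *thinned* if $m_s>Km_{s-1}$. For a thinned shell, $M_s=KM_{s-1}$ and $w_s<w_{s-1}$. For any other shell, $w_s=w_{s-1}$. In all cases, $M_{s-1}\le M_s\le KM_{s-1}$.

A server $i$ in shell $s$ has $m(t_i)\ge m_{s-1}$, and therefore
$$w_s\le\lambda_i\le w_{s-1}.\tag{5}$$
In particular, all weights lie in $(0,1]$.

Within shell $s$, the number $t_i$ takes at most $1+\log_2S\le S$ values. At most $m(t)$ servers have $t_i=t$. Hence the second terms in Definition 4 sum to at most $M_{s-1}$ over the shell.

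**(a)** Only the bound on $\lambda(P(t))$ remains. We show by induction that the first $s$ shells have total weight at most $2M_s$. The case $s=0$ is trivial. If shell $1$ is not thinned, its weight is $M_1$. A later shell that is not thinned adds $M_s-M_{s-1}$, by (5). A thinned shell adds at most $M_s+M_{s-1}$, for a total of at most $M_s+3M_{s-1}\le2M_s$.

**(b)** By (5), every server in $P(t)$ has weight at least $w_{s(t)}=M(t)/|P(t)|$.

**(c)** Let $s=s(t)$. If none of the first $s$ shells is thinned, then every weight is at most $1=w_s$, and the claim follows.

Otherwise, let $u\le s$ be the last thinned shell among them, so that $w_u=w_s$. Servers beyond shell $u$ have weight at most $w_s$. Servers in shell $u$ exceed the weight $w_s$ by at most $M_{u-1}$ in total. The earlier shells weigh at most $2M_{u-1}$. Thus
$$\lambda(Y)\le w_s|Y|+3M_{u-1}\le w_s|Y|+3M_s/K.$$

**(d)** Let $s=s(t)$, and suppose that $d_i\le t$. If $i$ lies in shell $s$, then $t_i\le t$, so $\lambda_i\ge M_{s-1}/(S\,m(t))$. If $i$ lies in an earlier shell, then $\lambda_i\ge w_{s-1}\ge M_{s-1}/m(t)$. Finally, $M_{s-1}\ge M(t)/K$ and $KS=K^3$. ∎

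### A.5 Proof of Lemma 5

If $n=0$, let $t=\min\{4\rho_h,\max_id_i\}$. If $n\ge1$, let $t$ be the number of the form $2^u\delta$ in $[4D,8D)$. Write
$$P=P(t),\qquad Q=\{i:d_i\le t\},\qquad M=M(t).$$
Since $t\ge D$, we have $M\ge M(D)$. By Lemma 3(c), $I\subseteq Q\subseteq P$. Every $i\in P$ satisfies
$$d_i\le St\le8S\rho_h\le R_h/4.$$

**The weight of the close servers.** Suppose that $|P|\ge b^{h-1-\nu}$ for some $\nu\ge0$. Lemma 4(c) then gives $\lambda(N_j)\le2b^{j-h+1+\nu}M$ for all $j\ge h$. Summing the geometric series,
$$V\le3b^\nu c_hM,\qquad\sum_{j>h}c_j\lambda(N_j)\le b^\nu c_hM/K.\tag{6}$$
By Lemma 3(a), we may always take $\nu=n$.

**The gain from the remote servers.** Call an $h$-remote server $i\in P$ *sheltered* if $B_i=B(x_i,d_i/10)$ contains at least $b^{h-1}$ points of $A$, and *exposed* otherwise. We record two facts.

- **(F1)** An exposed server contributes at least $\frac{\Gamma}{10C}c_h\lambda_i$ to $G$. This is Lemma 2(d) with $j=h$, since $\rho_{h-1}\le D$.
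- **(F2)** An $h$-remote server with $d_i\le10D$ contributes at least $c_h\lambda_i/20$ to $G$. Indeed, Lemma 2(c) gives $\Delta_i^h\le11D/C-D\le-d_i/20$.

We now distinguish three cases.

**Case 1: $n\ge1$ and $|Q|\le100b^h$.** By Lemma 4(d), every $i\in I$ has $\lambda_i\ge M/(100K^3b^h)$. Since $\Gamma/(2C)=K^8/2$, Lemma 3 gives
$$G\ge b^{h-n-1}\cdot\frac{M}{100K^3b^h}\cdot\frac{c_h}{3}\Big(\frac{K^8}{2}\Big)^n\ge K^3b^nc_hM.$$
The last step uses $K^8/(2b)\ge bK^7$ and $300b\le K$. By (6) with $\nu=n$, we have $U_{\rm cl}\le V\le3b^nc_hM$. All three claims follow.

**Case 2: $n\ge1$, $|Q|>100b^h$, and $Q$ contains no sheltered server.** Since $|N_h|<b^h$, at least $0.99|Q|$ servers of $Q$ are exposed. By Lemma 4(d) and (F1),
$$G\ge0.99\cdot\frac{M}{K^3}\cdot\frac{K^8}{10}\,c_h\ge K^4c_hM.$$
By (6) with $\nu=0$, we have $U_{\rm cl}\le V\le3c_hM$. Again all three claims follow.

**Case 3: neither of the above.** Let $W=N_h\setminus I$. We claim that $|W|\le|P|/100$, that $|P|\ge b^{h-1}$, and that every sheltered server has $d_i\le10D$.

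Suppose first that $n=0$. Then $|P|\ge|I|\ge b^{h-1}$, and
$$|W|\le b^h-b^{h-1}\le|P|/100.$$
The ball $B(o,D/2)$ contains at least $b^{h-1}$ points of $A$. By (∗), it meets $B_i$ for every sheltered server $i$. Hence $d_i\le D+D/2+d_i/10$, and so $d_i\le10D$.

Suppose instead that $n\ge1$. Then $|P|\ge|Q|>100b^h>100|W|$, and $Q$ contains a sheltered server $i'$. By (∗), the ball $B_{i'}$ meets $B_i$ for every sheltered server $i$. Hence
$$d_i-d_{i'}\le d(x_i,x_{i'})\le(d_i+d_{i'})/10.$$
So $d_i\le\frac{11}9d_{i'}<\frac{88}9D<10D$. This proves the claim.

Every server in $P\setminus W$ either belongs to $I$ or is $h$-remote. By Lemma 3(b), (F1) and (F2), each such server contributes at least $c_h\lambda_i/20$ to $G$. Lemma 4(b) now gives
$$G\ge\frac{0.99}{20}\,c_hM\ge\frac{c_hM}{21}.$$
Servers in $I$ have no positive terms. By Lemma 2(a), Lemma 4(c), and (6) with $\nu=0$,
$$U_{\rm cl}\le c_h\lambda(W)+\sum_{j>h}c_j\lambda(N_j)\le\Big(\frac1{100}+\frac4K\Big)c_hM\le0.014\,c_hM\le0.3\,G.$$
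Finally, $V\le3c_hM\le100\,G$. ∎

### A.6 Proof of Lemma 6

No server is $J$-remote. In this proof, all sums over $j$ therefore range over $h\le j<J$. For these levels, $CD<R_j<\infty$.

**Step 1: reduction to the values $M(R_j)$.** By Lemma 2(c), the positive terms of the remote servers at level $j$ sum to at most
$$\frac{c_j}{C}\sum_i\lambda_i\min\{1,R_j/d_i\}.$$
Group the servers according to whether $d_i\le R_j$ or $S^{u-1}R_j<d_i\le S^uR_j$ for some $u\ge1$. Lemma 4(a) gives
$$\sum_i\lambda_i\min\{1,R_j/d_i\}\le2M(R_j)\Big(1+\sum_{u\ge1}K^uS^{1-u}\Big)\le4KM(R_j).$$
Consequently,
$$U_{\rm rem}\le\frac{4K}{C}\,\Sigma,\qquad\text{where }\ \Sigma=\sum_jc_jM(R_j).\tag{7}$$

**Step 2: servers that lie between two branching radii help.** Put $T_h=CD$, and put $T_j=R_{j-1}$ for $j>h$. In both cases, $T_j\ge\max\{R_{j-1},CD\}$. Let $F_j$ be the set of $j$-remote servers with
$$20T_j<d_i\le R_j/4.$$

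Fix $i\in F_j$. Then $D_i\ge d_i-D>d_i/10+R_{j-1}$, so $B_i$ is disjoint from $B(o,R_{j-1})$. Both balls lie in the open ball of radius $R_j$ around $o$, and the second contains at least $b^{j-1}$ points of $A$. By (∗), $B_i$ contains fewer than $b^{j-1}$ points of $A$. Lemma 2(d) gives
$$\Delta_i^{j-1}\le\rho_{j-1}-\frac{d_i}{10C}\le-\frac{d_i}{20C}.$$
Distinct pairs $(i,j)$ give distinct terms of $G$, and $c_{j-1}=\Gamma c_j$. Therefore
$$\sum_jc_j\lambda(F_j)\le\frac{20C}{\Gamma}\,G.\tag{8}$$

**Step 3: a recursion over levels.** Since $R_j/S^2\ge D\ge\delta$, Lemma 4(a) and (b) give
$$M(R_j)\le K^2M(R_j/S^2)\le K^2\lambda\big(P(R_j/S^2)\big).$$
Every server in $P(R_j/S^2)$ has $d_i\le R_j/S\le R_j/4$. Such a server lies in $N_j$, lies in $F_j$, or has $d_i\le20T_j$. The servers of the last kind have total weight at most $2M(20T_j)\le2KM(T_j)$. Thus
$$M(R_j)\le2K^3M(T_j)+K^2\lambda(N_j)+K^2\lambda(F_j).$$
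Multiplying by $c_j$ and summing over $j$ gives
$$\Sigma\le2K^3c_hM(CD)+\frac{2K^3}{\Gamma}\,\Sigma+K^2V+K^2\sum_jc_j\lambda(F_j).$$
We have $2K^3/\Gamma\le1/2$. Also, $M(CD)\le K^6M(D)$ because $C=S^6$. Using (8), we conclude that
$$\Sigma\le4K^9c_hM(D)+2K^2V+\frac{40K^2C}{\Gamma}\,G.$$
Substituting this into (7), with $C=K^{12}$ and $\Gamma=K^{20}$, proves the lemma. ∎
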